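\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{THM}{Main Theorem}
\newtheorem*{PROP}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\En}{\mathcal E}
\newcommand{\bH}{\overline H}
\newcommand{\bR}{\overline R}
\newcommand{\eps}{\varepsilon}
\newcommand{\rato}{\dashrightarrow}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\title[Entropy on irreducible symplectic manifolds]{On the topological entropy of birational transformations of irreducible symplectic manifolds}
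\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a bimeromorphic transformation of an irreducible symplectic manifold $X$. The dynamical degrees of $f$ bound its topological entropy from above, but in the presence of indeterminacy points Yomdin's theorem gives no bound from below. We prove that the entropy is always at least the logarithm of the spectral radius of $f^*$ on $H^2(X,\Z)$, and that the Gromov--Yomdin formula holds whenever $X$ and $f$ are defined over a number field. No dynamical degree is assumed to dominate the others.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A compact K\"ahler manifold $X$ is \textbf{irreducible symplectic} when $\pi_1(X)$ is trivial and $H^0(X,\Omega^2_X)=\C\sigma$ for a symplectic form $\sigma$. We write $2n$ for its dimension; the case $n=1$ is that of $K3$ surfaces. From $n=2$ on, a bimeromorphic transformation of $X$ may have indeterminacy points which cannot be removed by passing to an iterate or to another irreducible symplectic model (see \cite{HT} for an example).

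Let $f\colon M\rato M$ be a dominant meromorphic map of a compact K\"ahler manifold $(M,\omega)$ of dimension $d$. Its complexity can be measured by the \textbf{topological entropy} $\htop(f)$, which counts orbits, or by the \textbf{dynamical degrees}
$$\lambda_p(f)=\lim_{k\to+\infty}\delta_p(k)^{1/k},\qquad \delta_p(k)=\int_M (f^k)^*\omega^p\wedge\omega^{d-p}.$$
For holomorphic maps the two are related by the formula of Gromov and Yomdin \cite{Gr1,Yo}:
\begin{equation}
\label{GY}
\htop(f)=\max_p\log\lambda_p(f).
\end{equation}
Thus an automorphism of a $K3$ surface has entropy $\log\lambda_1(f)$, and Oguiso \cite{Og} showed that an automorphism of $X$ has entropy $n\log\lambda_1(f)$.

For meromorphic maps the inequality $\leq$ in \eqref{GY} is due to Dinh and Sibony \cite{DS}. The opposite one can fail: Guedj \cite{Gu1} observed that $(z,w)\mapsto(z^2,w+1)$ has zero entropy on $\Pj^2$, although $\lambda_1=\lambda_2=2$. It has been established for maps of large topological degree \cite{Gu2}, for surface maps satisfying an energy condition \cite{BD,Du,DDG}, for generic maps in certain families on $\Pj^d$ \cite{DTV,Vi}, and for birational maps of surfaces and some Cremona transformations defined over number fields \cite{JR,GV}. In these works, as in the recent \cite{LZ}, one dynamical degree is strictly larger than all the others.

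To our knowledge, neither this property nor an energy condition is known for general transformations of irreducible symplectic manifolds. Their study has relied on the algebraic entropy $\log\lambda_1(f)$ (see for instance \cite{DO}), leaving open whether $\lambda_1(f)>1$ forces the topological entropy to be positive. We show that it does.

\begin{THM}
Let $f$ be a bimeromorphic transformation of an irreducible symplectic manifold $X$ of dimension $2n$.
\begin{enumerate}
\item We have $\htop(f)\geq\log\lambda_1(f)$. In particular $\htop(f)>0$ if and only if $f^*$ has an eigenvalue of modulus $>1$ on $H^2(X,\C)$.
\item If $X$ and $f$ are defined over a number field, then
$$\htop(f)=\max_p\log\lambda_p(f)=\log\lambda_n(f).$$
\item The formula of point $(2)$ holds for Lebesgue almost every member of any family of pairs $(X,f)$ defined over a number field.
\end{enumerate}
\end{THM}

By a family we mean a smooth projective morphism $\mathcal X\to T$ onto a smooth irreducible variety, with irreducible symplectic fibres, together with a birational transformation of $\mathcal X$ over $T$. Every pair with $X$ projective belongs to a family defined over a number field.

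\begin{rem}
\label{models}
If $X$ is projective, the lower bounds in $(1)$ and $(2)$ come from invariant probability measures which give no mass to proper subvarieties. Both statements therefore remain true on every projective manifold birational to $X$.

If $X$ is not projective, formula \eqref{GY} reduces to the case of automorphisms (Lemma \ref{nonprojective}). We do not prove it for every projective $X$: on the null set left out by point $(3)$, we only obtain $\log\lambda_1(f)\leq\htop(f)\leq\log\lambda_n(f)\leq n\log\lambda_1(f)$.
\end{rem}

All three points rest on a version of Yomdin's theorem which is valid on any projective manifold. For $0\leq p\leq d$, consider the probability measures
\begin{equation}
\label{measures}
\nu_k=\frac{(f^k)^*\omega^p\wedge\omega^{d-p}}{\delta_p(k)},\qquad \mu_k=\frac1k\sum_{j=0}^{k-1}f^j_*\nu_k.
\end{equation}

\begin{PROP}
Let $f$ be a birational transformation of a projective manifold $M$, with indeterminacy locus $\mathcal I$. Suppose that, along some subsequence, $\mu_k$ converges to $\mu$ and the integrals $\int\log\dist(\cdot,\mathcal I)\,d\mu_k$ are bounded from below. Then $\mu(\mathcal I)=0$, the measure $\mu$ is invariant, and $h_\mu(f)\geq\log\lambda_p(f)$.
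\end{PROP}

\begin{rem}
De Th\'elin and Vigny \cite[Theorem 1]{DTV} proved this under the stronger assumption that the integrals converge to $\int\log\dist(\cdot,\mathcal I)\,d\mu>-\infty$. We follow their strategy, with a different treatment of the orbits that pass near $\mathcal I$. The weaker hypothesis is needed for points $(2)$ and $(3)$.
\end{rem}

Section \ref{degrees} fixes the conventions on degrees and entropy. Section \ref{symplectic} gives the two properties of $\sigma$ that we use: its powers can replace the factors of $\nu_k$ which are neither expanded nor contracted, and $\sigma^{n-1}$ vanishes on $\mathcal I$. In Section \ref{proofs} we prove the Proposition, then point $(1)$ by an energy estimate. Points $(2)$ and $(3)$ are proved in Section \ref{arithmetic} by means of arithmetic intersection theory.

\section{Dynamical degrees and entropy}
\label{degrees}

In this section $f$ is a bimeromorphic transformation of a compact K\"ahler manifold $(M,\omega)$ of dimension $d$. Here and below, $C$ denotes a positive constant which may change from line to line and does not depend on the iterates under consideration.

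\subsection{Degrees}

A \emph{model} of $M$ is a compact K\"ahler manifold with a bimeromorphic morphism onto $M$. Unless we say otherwise, forms are regarded as smooth forms on a dense Zariski open subset of $M$, and products, derivatives and integrals are computed there. In particular, the change of variables by $f$ preserves integrals. For $k\in\Z$ we set
$$\omega_k=(f^k)^*\omega.$$
This form is closed, semipositive and smooth on a suitable model.

By \cite{DS} we have $\delta_p(k+l)\leq C\delta_p(k)\delta_p(l)$ for $k,l\geq0$. Hence the limit defining $\lambda_p(f)$ exists, and
\begin{equation}
\label{fekete}
\delta_p(k)\geq C^{-1}\lambda_p(f)^k.
\end{equation}
The dynamical degrees are invariant under bimeromorphic conjugacy, the sequence $p\mapsto\log\lambda_p(f)$ is concave, and $\lambda_p(f^{-1})=\lambda_{d-p}(f)$.

\subsection{Entropy}

Let $M^\circ$ be the set of points at which all the $f^k$, $k\in\Z$, are local biholomorphisms. It is invariant, and its complement is a countable union of proper analytic subsets. Let $N(k,\eps)$ be the maximal number of points of $M^\circ$ whose orbits are pairwise more than $\eps$ apart at some time $0\leq j<k$. Then
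$$\htop(f)=\sup_{\eps>0}\limsup_{k\to+\infty}\frac1k\log N(k,\eps).$$
This is also the entropy of the shift on the closure in $M^{\N}$ of the set of orbits of points of $M^\circ$ (see \cite{Gu1}). That closure contains all the forward orbits which avoid $\mathcal I$. By the variational principle and \cite{DS}, every invariant probability measure $\mu$ with $\mu(\mathcal I)=0$ thus satisfies
\begin{equation}
\label{variational}
h_\mu(f)\leq\htop(f)\leq\max_p\log\lambda_p(f).
\end{equation}

\section{Irreducible symplectic manifolds}
\label{symplectic}

In this section $X$ is an irreducible symplectic manifold of dimension $2n$ and $f$ is a bimeromorphic transformation of $X$. Our general reference is \cite[Part III]{GHJ}.

\subsection{The action on cohomology}

Put
$$\Theta_p=(\sigma\wedge\bar\sigma)^{n-p}\quad(0\leq p\leq n),\qquad dV=\Theta_0.$$
The form $f^*\sigma$ is a multiple of $\sigma$ and the total volume is preserved, so all the $\Theta_p$ are $f$-invariant. For semipositive $(1,1)$-forms $\alpha_1,\dots,\alpha_{2p}$ we have
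\begin{equation}
\label{positivity}
0\leq\alpha_1\wedge\dots\wedge\alpha_{2p}\wedge\Theta_p\leq C\,\alpha_1\wedge\dots\wedge\alpha_{2p}\wedge\omega^{2n-2p}.
\end{equation}
Indeed, at each point the product of the $\alpha_i$ is a sum of terms $\xi\wedge\bar\xi$ with $\xi$ of type $(2p,0)$, and $|\xi\wedge\sigma^{n-p}|^2\leq C|\xi|^2$.

Up to a positive factor, the Beauville--Bogomolov form is given on $H^{1,1}(X,\R)$ by
$$q(\alpha,\beta)=\int_X\alpha\wedge\beta\wedge\Theta_1,$$
and its signature there is $(1,h^{1,1}-1)$. The map $f$ is an isomorphism in codimension $1$. It acts on $H^2(X,\Z)$ by a Hodge isometry, and $(f^k)^*=(f^*)^k$ on this group. Hence $\lambda=\lambda_1(f)$ is the spectral radius of $f^*$.

One says that $f$ is \emph{loxodromic} if $\lambda>1$. In this case $\lambda$ and $\lambda^{-1}$ are simple eigenvalues. Their eigenlines are the only invariant isotropic lines in $H^{1,1}(X,\R)$, and they are irrational (see \cite{Og,LB}). The form $q$ is negative definite on the orthogonal complement of these lines, so that on $H^{1,1}(X,\R)$
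\begin{equation}
\label{growth}
\|(f^k)^*\|\leq C\lambda^{|k|}\qquad(k\in\Z).
\end{equation}
If $f$ is not loxodromic, all its dynamical degrees are equal to $1$ by concavity. Then $\htop(f)=0$ and there is nothing to prove; the normalized volume serves as the measure of Remark \ref{models}.

\begin{lemma}
\label{nonprojective}
If $X$ is not projective and $f$ is loxodromic, then some iterate of $f$ is an automorphism, and \eqref{GY} holds for $f$.
\end{lemma}
\begin{proof}
By Huybrechts' projectivity criterion, $q\leq0$ on $NS(X)$. The kernel of $q$ on $NS(X)$ spans a rational, invariant and isotropic subspace, so it is zero. Thus $NS(X)$ is negative definite, and some iterate $g=f^m$ acts trivially on it.

The class of any curve is $q$-dual to an element of $NS(X)\otimes\Q$. Therefore $g^*[\omega]$, which lies in the positive cone, has positive degree on all curves. It is a K\"ahler class by \cite{Bo}, and $g$ is an automorphism by \cite{Fu}. Since $\htop(f)\geq\htop(g)/m$, formula \eqref{GY} for $g$ implies the same formula for $f$.
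\end{proof}

\subsection{Symplectic symmetry}

The singular values of a symplectic map come in inverse pairs, a fact which is also used in \cite{Ja} for automorphisms.

\begin{lemma}
\label{symmetry}
For $0\leq p\leq n$ we have $\lambda_p(f)=\lambda_{2n-p}(f)$, and
$$\omega_k^p\wedge\omega^{2n-p}\leq C\,\omega_k^p\wedge\omega^p\wedge\Theta_p\qquad(k\in\Z).$$
In particular $\lambda_n(f)=\max_p\lambda_p(f)$.
\end{lemma}
\begin{proof}
Any two K\"ahler forms are comparable, so we may take for $\omega$ a Ricci-flat form. After scaling it, there is at each point a unitary coframe $(e_{\pm1},\dots,e_{\pm n})$ in which $\sigma=\sum_{j>0}e_j\wedge e_{-j}$. In such coframes, the differential of $f^k$ is an element of $Sp(2n,\C)$ times a scalar of modulus $1$. By the Cartan decomposition we can choose the coframe so that
$$\omega_k=i\sum_j t_j\,e_j\wedge\bar e_j,\qquad t_1\geq\dots\geq t_n\geq1,\qquad t_{-j}=t_j^{-1}.$$
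The elementary symmetric functions of degrees $p$ and $2n-p$ of the $t_j$ are equal, whence $\delta_p(k)=\delta_{2n-p}(k)$. They are at most $Ct_1\cdots t_p$, so the left-hand side of the inequality is at most $Ct_1\cdots t_p\,dV$.

Now expand $\omega_k^p$ and $\omega^p$ in the right-hand side. All terms are nonnegative. The one with indices $1,\dots,p$ in $\omega_k^p$ and $-1,\dots,-p$ in $\omega^p$ is a fixed positive multiple of $t_1\cdots t_p\,dV$, which proves the inequality. The last assertion follows from concavity.
\end{proof}

Pushing this inequality forward by $f^b$, and using \eqref{fekete} and the invariance of $\Theta_p$, we get the following bound.

\begin{cor}
\label{domination}
For $p\leq n$, the measures \eqref{measures} satisfy
$$\mu_k\leq\frac{C}{k\,\lambda_p(f)^k}\sum_{b=0}^{k-1}\omega_{k-b}^p\wedge\omega_{-b}^p\wedge\Theta_p.$$
\end{cor}

\subsection{The indeterminacy locus}

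\begin{lemma}
\label{null}
Suppose that $X$ is projective. If $\iota\colon Z\to X$ is a holomorphic map from a manifold and $\iota(Z)\subset\mathcal I$, then $\iota^*\sigma^{n-1}=0$.
\end{lemma}
\begin{proof}
For reasons of degree, it is enough to show that $\int_W\Theta_1=0$ for each component $W$ of $\mathcal I$ of codimension $2$.

Let $f$ restrict to an isomorphism $U\to U'$ between open sets whose complements have codimension at least $2$. Let $A',B'$ be general members of a very ample linear system, and let $A,B$ be their pull-backs by $f$. Both $A$ and $B$ contain $\mathcal I$, so $W$ is a component of the effective cycle $A\cdot B$.

Write $A\cdot B=Z_0+Z_1$, where $Z_0$ gathers the components which meet $U$. Every component of $A'\cdot B'$ meets $U'$, and $\Theta_1$ is invariant. Hence
$$\int_{Z_0}\Theta_1=\int_{A'\cdot B'}\Theta_1=q(A',B')=q(A,B)=\int_{Z_0+Z_1}\Theta_1.$$
The integral of $\Theta_1$ on each component of $Z_1$ is nonnegative, so it is zero.
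\end{proof}

\section{Proof of the main results}
\label{proofs}

\subsection{Reparametrizations}
\label{reparametrizations}

In this paragraph and the next one, $M\subset\Pj^N$ is a projective manifold of dimension $d$ and $f$ is a birational transformation of $M$.

Write $f=[s_0:\dots:s_N]$, where the $s_i$ are sections of a hermitian line bundle with common zero set $\mathcal I$. Scale the metric so that $Q=\sum\|s_i\|^2\leq1$, and put
$$\varphi=-\log Q\geq0.$$
We have $Q\leq C\dist(\cdot,\mathcal I)^2$, and by {\L}ojasiewicz's inequality $Q$ is bounded from below by a multiple of a power of $\dist(\cdot,\mathcal I)$. So the hypothesis of the Proposition means that $\int\varphi\,d\mu_k$ is bounded along the subsequence.

We embed $\Pj^N$ in the euclidean space $E$ of hermitian matrices by $[z]\mapsto(z_i\bar z_j/|z|^2)$. Then $f=P/Q$, where $P=(\langle s_i,s_j\rangle)$ is a smooth map from $M$ to $E$. Extend $P$ and $Q$ to smooth compactly supported maps on $E$, and put $\tilde f=P/Q$ on $\{Q>0\}$. For some $c_0\geq0$ we have
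\begin{equation}
\label{derivative}
\|D\tilde f(x)\|\leq e^{c_0+2\varphi(x)}\qquad(x\in M\setminus\mathcal I).
\end{equation}

Let $\square=[0,1]^{2d}$ and fix an integer $r\geq2$. For a $C^r$ map $g$ on $\square$, let $\|g\|_r$ be the supremum of the norms of its derivatives of orders $1,\dots,r$. This quantity can be divided by any given constant by cutting $\square$ into a bounded number of cubes and rescaling them; we call this a subdivision. We use Yomdin's lemma in the following form (see \cite{Yo} and \cite[\S3]{Gr2}, and \cite{Bu} for the underlying algebraic lemma).

\begin{thm}
\label{yomdin}
Let $g\colon\square\to\R^{d'}$ be a $C^r$ map with $\|D^rg\|\leq A$, where $A\geq1$. Then $\{|g|\leq2\}$ is covered by the images of at most $C(r,d,d')A^{2d/r}$ maps $\psi\colon\square\to\square$ such that $\|\psi\|_r\leq1$ and $\|g\circ\psi\|_r\leq1$.
\end{thm}

\begin{dfn}
Let $0<\eps\leq1$. A \emph{$j$-chart} is a $C^r$ map $\phi\colon\square\to M$ such that $f^i\circ\phi$ avoids $\mathcal I$ for $0\leq i<j$, $\|D\phi\|\leq1$ and $\|f^j\circ\phi\|_r\leq\eps$.
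\end{dfn}

\begin{lemma}
\label{one step}
There is a constant $C_1$, independent of $\eps$, with the following property. For every $j$-chart $\phi$, every $y\in M$ and every $t\in\N$, the set
$$\{x\in\phi(\square)\ :\ t\leq\varphi(f^jx)<t+1,\ |f^{j+1}x-y|\leq\eps\}$$
is covered by the images of at most $C_1e^{2dt/r}$ $(j+1)$-charts.
\end{lemma}
\begin{proof}
Let $\gamma=f^j\circ\phi$ and
$$g=(g_1,g_2)=e^t\big(Q\circ\gamma,\ \eps^{-1}(P-Qy)\circ\gamma\big).$$
Since $\|\gamma\|_r\leq\eps\leq1$, we have $\|g\|_r\leq Ce^t$. At the points of $\square$ which $\phi$ sends to the given set, $e^{-1}<g_1\leq1$ and $|g_2|\leq1$.

Apply Theorem \ref{yomdin} to $g$. Subdivide so that the image of each $g\circ\psi$ has diameter at most $1/10$, and discard the maps $\psi$ whose image contains none of the above points. The remaining ones satisfy $g_1\circ\psi\geq1/4$ and $|g\circ\psi|\leq2$. Hence $\gamma\circ\psi$ avoids $\mathcal I$, and
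$$\eps^{-1}(f\circ\gamma\circ\psi-y)=\frac{g_2\circ\psi}{g_1\circ\psi}$$
has its derivatives of orders $1,\dots,r$ bounded independently of $\eps$ and $t$. A last subdivision turns the maps $\phi\circ\psi$ into $(j+1)$-charts.
\end{proof}

We cannot afford the factor $C_1$ at every step, so we group the steps into blocks.

\begin{lemma}
\label{block}
There is a constant $C_2\geq1$ such that the following holds for each $m\geq1$, once $\eps$ is small enough in terms of $m$ and $r$. For every $j$-chart $\phi$, all $y_1,\dots,y_m\in M$ and every $\tau\in\N$, the set of $x\in\phi(\square)\cap M^\circ$ with
$$\sum_{i=0}^{m-1}\varphi(f^{j+i}x)\leq\tau\qquad\text{and}\qquad|f^{j+i}x-y_i|\leq\eps\quad(1\leq i\leq m)$$
is covered by the images of at most $C_2e^{2d(c_0m+2\tau)/r}$ $(j+m)$-charts.
\end{lemma}
\begin{proof}
Apply Lemma \ref{one step} $m$ times, for each possible list of integer parts of the $\varphi(f^{j+i}x)$. We get a cover by at most $(\tau+1)^mC_1^me^{2d\tau/r}$ charts. This number is at most $e^{4d\tau/r}$ as soon as $\tau\geq\tau_0$, where $\tau_0$ does not depend on $\eps$.

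Suppose now that $\tau<\tau_0$ and that the set contains a point $x$. Then $f^jx$ belongs to the compact set
$$\{z\in M\ :\ \varphi(f^iz)\leq\tau_0\text{ for }0\leq i<m\}.$$
On a fixed compact neighbourhood of this set in $E$, the successive iterates $\tilde f,\dots,\tilde f^m$ are defined and smooth. For small $\eps$ the neighbourhood contains the image of $\gamma=f^j\circ\phi$. By the chain rule and \eqref{derivative}, the map $g=\eps^{-1}(\tilde f^m\circ\gamma-y_m)$ satisfies
$$\|D^rg\|\leq\|D\tilde f^m(f^jx)\|+O(\eps)\leq2e^{c_0m+2\tau}$$
for small $\eps$, the implicit constant depending only on $f$, $m$ and $r$. One application of Theorem \ref{yomdin} gives the required charts.
\end{proof}

For integers $B,k\geq1$ let
$$G_k=\Big\{x\in M^\circ\ :\ \sum_{j=0}^{k-1}\varphi(f^jx)\leq Bk\Big\}.$$

\begin{lemma}
\label{bowen}
Given $B$ and $\eta>0$, there exist $\eps>0$ and $C$ such that, for every $k$ and every Borel set $Z\subset G_k$ with $\diam f^j(Z)\leq\eps$ for $0\leq j\leq k$,
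$$\int_Z\omega_k^p\wedge\omega^{d-p}\leq Ce^{\eta k}.$$
\end{lemma}
\begin{proof}
Cut $\{0,\dots,k-1\}$ into $l=\lceil k/m\rceil$ intervals of length at most $m$. For $x\in Z$, let $\tau_i$ be the sum of the $\varphi(f^jx)$ over the $i$-th interval, rounded up to an integer. Then $\sum\tau_i\leq(B+1)k$, so the number of possible sequences $(\tau_i)$ is at most
$$\binom{(B+1)k+l}{l}\leq\big(e(B+2)m\big)^l.$$
Cover $M$ by finitely many $0$-charts. For each sequence $(\tau_i)$, apply Lemma \ref{block} to the intervals in turn, the points $y_i$ being taken along the orbit of one point of $Z$. We obtain a cover of $Z$ by at most
$$C\,\big(e(B+2)mC_2\big)^{l}\,e^{2d(c_0+2B+2)k/r}$$
$k$-charts. Choosing first $r$ large, then $m$ large and finally $\eps$ small, we make this number at most $Ce^{\eta k}$.

If $\phi$ is a $k$-chart, both $\phi$ and $f^k\circ\phi$ have derivative at most $1$. By the area formula, the mass of $\omega_k^p\wedge\omega^{d-p}$ on $\phi(\square)$ is uniformly bounded, and the lemma follows.
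\end{proof}

\subsection{Proof of the Proposition}

\begin{proof}[Proof of the Proposition in Section \ref{intro}]
Let $k$ run through the given subsequence, and let $A$ be a bound for $\int\varphi\,d\mu_k$. As $\varphi$ is lower semicontinuous, $\int\varphi\,d\mu\leq A$. So $\mu(\mathcal I)=0$, and $f$ is continuous $\mu$-almost everywhere. Since $f_*\mu_k-\mu_k\to0$, the measure $\mu$ is invariant.

We may assume that $\lambda_p(f)>1$. Fix an integer $B>A$ and $0<\eta<\log\lambda_p(f)$, and let $\eps$ be given by Lemma \ref{bowen}. Choose a finite partition $\mathcal P$ of $M$ into sets of diameter at most $\eps$ with $\mu$-null boundaries, and put $\mathcal P^k=\bigvee_{j=0}^{k-1}f^{-j}\mathcal P$.

By Markov's inequality, $\nu_k(G_k)\geq1-A/B$. By Lemma \ref{bowen} and \eqref{fekete}, each cell of $\mathcal P^{k+1}$ meets $G_k$ in a set of $\nu_k$-measure at most $Ce^{\eta k}\lambda_p(f)^{-k}$. Hence
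\begin{align*}
H_{\nu_k}(\mathcal P^k)&\geq H_{\nu_k}\big(\mathcal P^{k+1}\vee\{G_k,M\setminus G_k\}\big)-O(1)\\
&\geq(1-A/B)(\log\lambda_p(f)-\eta)\,k-O(1).
\end{align*}
For $m<k$, Misiurewicz's inequality \cite[proof of Theorem 8.6]{Wa} reads
$$\frac1mH_{\mu_k}(\mathcal P^m)\geq\frac1kH_{\nu_k}(\mathcal P^k)-\frac{2m}k\log\#\mathcal P.$$
The cells of $\mathcal P^m$ have $\mu$-null boundaries, so we can let $k\to+\infty$ with $m$ fixed. Letting then $m\to+\infty$, we find $h_\mu(f)\geq(1-A/B)(\log\lambda_p(f)-\eta)$. It remains to let $B\to+\infty$ and $\eta\to0$.
\end{proof}

\subsection{Tame functions}

For the rest of this section $X$ is a projective irreducible symplectic manifold, $f$ is loxodromic, $\lambda=\lambda_1(f)$ and $\Theta=\Theta_1$. We normalize $d^c$ by $dd^c=\frac i\pi\partial\bar\partial$.

We adapt the energy which Bedford and Diller \cite{BD} use on surfaces, by inserting the factor $\Theta$. Its finiteness is a hypothesis in their setting. Here it will follow from Lemma \ref{null} and from the invariance of the volume.

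\begin{dfn}
A real function $u$ is \emph{tame} if there are a model $Y$ of $X$ and a simple normal crossing divisor $D\subset Y$ such that
\begin{enumerate}
\item $\sigma^{n-1}$ restricts to zero on each component of $D$;
\item locally on $Y$, $u$ is the sum of a smooth function and of $\sum a_i\log|z_i|$, where $a_i\in\R$ and the $z_i$ are equations of the components of $D$.
\end{enumerate}
\end{dfn}

These conditions persist on any higher model where the preimage of $D$ has simple normal crossings. Hence tame functions form a vector space, which is stable under composition with $f^{\pm1}$. They belong to $L^s(dV)$ for all $s<\infty$. With our conventions, $dd^cu$ is a smooth form on $Y$.

The function $\varphi$ of Paragraph \ref{reparametrizations} is tame: principalize the ideal generated by the $s_i$, and apply Lemma \ref{null}.

For tame functions $u,v$ and a closed real $(1,1)$-form $\alpha$ which is smooth on some model, put
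$$\En_\alpha(u,v)=\int_Xdu\wedge d^cv\wedge\alpha\wedge\Theta.$$
This expression is symmetric in $u$ and $v$, and positive semidefinite when $\alpha\geq0$.

\begin{lemma}
\label{stokes}
The integrand of $\En_\alpha(u,v)$ is smooth on a model, and
\begin{align}
\En_\alpha(u,v)&=-\int_Xu\,dd^cv\wedge\alpha\wedge\Theta,\label{stokes1}\\
\En_{dd^cv}(u,u)&=-\int_Xv\,(dd^cu)^2\wedge\Theta.\label{stokes2}
\end{align}
\end{lemma}
\begin{proof}
Take a pair $(Y,D)$ which is suitable for $u$, $v$ and $\alpha$. Near a point of a component $\{z=0\}$ of $D$ we can write $\sigma^{n-1}=dz\wedge\zeta_1+z\zeta_2$ with $\zeta_1,\zeta_2$ holomorphic, so that
$$\frac{dz}z\wedge\sigma^{n-1}=dz\wedge\zeta_2.$$
It follows that $\xi=\partial u\wedge\sigma^{n-1}$ is smooth on $Y$. It restricts to zero on each component of $D$, as one sees at a general point of the component. The same holds for $v$, which proves the first assertion.

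The form $d^cv\wedge\alpha\wedge\Theta$ is smooth on $Y$, and $u$ belongs to $W^{1,1}(Y)$. Stokes' formula gives \eqref{stokes1}.

The form $\Psi=du\wedge d^cu\wedge\Theta=\frac i\pi\xi\wedge\bar\xi$ is smooth on $Y$ and restricts to zero on the components of $D$. Moreover $dd^c\Psi=-(dd^cu)^2\wedge\Theta$. In the sense of currents on $Y$, the $dd^c$ of $v$ differs from the smooth form $dd^cv$ by a combination of the components of $D$. Testing it against $\Psi$ gives \eqref{stokes2}.
\end{proof}

\begin{lemma}
\label{potentials}
For $k\geq0$ we can write
$$\lambda^{-k}\omega_{\pm k}=\beta_k^\pm+dd^cg_k^\pm,\qquad g_k^\pm=\sum_{i=0}^{k-1}\lambda^{-i}\,u^\pm_{k,i}\circ f^{\pm i}.$$
Here the $\beta_k^\pm$ lie in a bounded subset of a finite-dimensional space of smooth closed forms on $X$, and the $u^\pm_{k,i}$ lie in a bounded subset of a finite-dimensional space of tame functions.
\end{lemma}
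\begin{proof}
We treat the sign $+$; for the other one, replace $f$ by $f^{-1}$. Choose smooth representatives $\theta(c)$ of the classes $c\in H^{1,1}(X,\R)$, depending linearly on $c$, with $\theta([\omega])=\omega$. Let $\pi\colon Y\to X$ be a resolution of $f$ which is an isomorphism over $X\setminus\mathcal I$ and for which $D=\pi^{-1}(\mathcal I)$ is a simple normal crossing divisor.

The class of $(f\circ\pi)^*\theta(c)-\pi^*\theta(f^*c)$ is killed by $\pi_*$, so it is a real combination of the components of $D$. By the Poincar\'e--Lelong formula, the $\partial\bar\partial$-lemma and Lemma \ref{null},
$$f^*\theta(c)=\theta(f^*c)+dd^cu(c)$$
for a tame function $u(c)$, which we can choose linear in $c$. With $c_j=(f^j)^*[\omega]$, an induction gives
$$\omega_k=\theta(c_k)+dd^c\sum_{i=0}^{k-1}u(c_{k-1-i})\circ f^i.$$
Divide by $\lambda^k$ and use \eqref{growth}.
\end{proof}

\subsection{The key lemma}

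For a tame function $u$ let
$$\|u\|_*^2=\sup_{j\in\Z}\lambda^{-|j|}\,\En_{\omega_j}(u,u).$$

\begin{lemma}[Key lemma]
\label{key}
Every tame function $u$ satisfies $\|u\|_*<+\infty$. Moreover there is a constant $C$ such that, for all tame $u$ and all $a,b\geq0$,
$$\Big|\int_Xu\,\omega_a\wedge\omega_{-b}\wedge\Theta\Big|\leq C\lambda^{a+b}\big(\|u\|_{L^1(dV)}+\|u\|_*\big).$$
\end{lemma}
\begin{proof}
Since $f$ preserves $dV$, Lemma \ref{potentials} shows that the functions $g_k^\pm$ are bounded in $L^s(dV)$ for each $s<\infty$.

Fix a model $Y$ on which $dd^cu$ is smooth, and a smooth volume form $dV_Y=\rho\,dV$ on $Y$. Locally $\rho$ is comparable to $|J|^{-2}$, where $J$ is the jacobian of $Y\to X$. So $\int\rho^{1+\eps}dV=\int\rho^\eps dV_Y$ is finite for small $\eps>0$. By H\"older's inequality, the $g_k^\pm$ are bounded in $L^1(dV_Y)$. Now \eqref{stokes2} gives
$$\lambda^{-k}\En_{\omega_{\pm k}}(u,u)=\En_{\beta_k^\pm}(u,u)-\int_Xg_k^\pm\,(dd^cu)^2\wedge\Theta.$$
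The first term is bounded, and so is the second one because $(dd^cu)^2\wedge\Theta$ is smooth on $Y$. Hence $\|u\|_*$ is finite.

Thus $\|\cdot\|_*$ is a seminorm on the space of tame functions, and it is bounded on the $u^\pm_{k,i}$. By the invariance of $\Theta$,
$$\En_{\omega_j}(v\circ f^i,v\circ f^i)=\En_{\omega_{j-i}}(v,v),$$
whence $\|v\circ f^i\|_*\leq\lambda^{|i|/2}\|v\|_*$. Therefore
\begin{equation}
\label{energy}
\|g_k^\pm\|_*\leq C\sum_{i\geq0}\lambda^{-i/2}\qquad\text{for all }k.
\end{equation}

Finally, Lemma \ref{potentials} and \eqref{stokes1} give
$$\lambda^{-a-b}\int_Xu\,\omega_a\wedge\omega_{-b}\wedge\Theta=\int_Xu\,\beta_a^+\wedge\beta_b^-\wedge\Theta-\En_{\beta_a^+}(u,g_b^-)-\lambda^{-b}\En_{\omega_{-b}}(u,g_a^+).$$
The first term has modulus at most $C\|u\|_{L^1(dV)}$. Write $\beta_a^+$ as the difference of two closed semipositive forms bounded by $C\omega$. By the Cauchy--Schwarz inequality and \eqref{energy}, the other two terms have modulus at most $C\|u\|_*$.
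\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of the Main Theorem, point (1)]
By Section \ref{symplectic}, we can suppose that $f$ is loxodromic and $X$ is projective. Consider the measures \eqref{measures} for $p=1$. By Corollary \ref{domination} and Lemma \ref{key}, every tame function $u\geq0$ satisfies
\begin{equation}
\label{test}
\int u\,d\mu_k\leq C\big(\|u\|_{L^1(dV)}+\|u\|_*\big)<+\infty.
\end{equation}
Take $u=\varphi$. The Proposition shows that any limit point $\mu$ of $(\mu_k)$ is invariant and has entropy at least $\log\lambda$. By \eqref{variational}, $\htop(f)\geq\log\lambda$.

Let us also check that $\mu$ gives no mass to a hypersurface $\{s=0\}$, as claimed in Remark \ref{models}. Choose a metric with $\|s\|\leq1$, and a smooth convex nondecreasing function $\chi$ on $(-\infty,0]$ with $\chi=-1$ on $(-\infty,-2]$ and $\chi(0)=0$. For $R\geq1$, the function $\chi_R=\chi(R^{-1}\log\|s\|)$ is smooth on $X$, takes values in $[-1,0]$, and satisfies $dd^c\chi_R\geq-CR^{-1}\omega$. By \eqref{stokes1},
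$$\En_{\omega_j}(\chi_R,\chi_R)\leq\int_X\big(dd^c\chi_R+CR^{-1}\omega\big)\wedge\omega_j\wedge\Theta=CR^{-1}q\big([\omega],(f^j)^*[\omega]\big).$$
So $\|\chi_R\|_*^2\leq C/R$ by \eqref{growth}. Moreover $\chi_R\to0$ in $L^1(dV)$ as $R\to+\infty$. By \eqref{test}, $\mu\{s=0\}\leq\int(-\chi_R)\,d\mu\to0$.
\end{proof}

\section{Transformations defined over a number field}
\label{arithmetic}

For $p\geq2$ the form $\Theta_p$ need not vanish on $\mathcal I$, and the argument above breaks down. As in \cite{JR,GV}, we bound an archimedean integral by a global arithmetic quantity instead.

In the next two paragraphs, $M\subset\Pj^N$ is a projective manifold of dimension $d$ and $f$ is a birational transformation of $M$. Both are defined over a number field $K\subset\C$.

\subsection{Arithmetic degrees}

We refer to \cite{Mo} for arithmetic intersection theory. Let $\mathcal M$ be the closure of $M$ in $\Pj^N_{\mathcal O_K}$. Let $\bH$ be the bundle $\mathcal O(1)$ on $\mathcal M$, with the Fubini--Study norm multiplied by $e^{-1}$. This is an ample hermitian line bundle, and we take $\omega=c_1(\bH)$.

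Any finite set of iterates $f^j$ become morphisms to $\mathcal M$ on some normal, generically smooth, projective arithmetic variety birational to $\mathcal M$. There the bundles $\bH_j=(f^j)^*\bH$ are nef, and big on the generic fibre. The intersection number of $d+1$ of them does not depend on the choice of this variety, and does not change when the same integer is added to all the indices. Put
$$\hat\delta_p(k)=\bH_k^{\,p}\cdot\bH_0^{\,d+1-p}\qquad(k\in\Z).$$
The sequence $\hat\delta_0(k)$ is constant. The growth of the other ones was determined by Song \cite{So}.

\begin{thm}
\label{song}
For $1\leq p\leq d$ we have $\lim_{k\to+\infty}\hat\delta_p(k)^{1/k}=\max\{\lambda_{p-1}(f),\lambda_p(f)\}$.
\end{thm}

\begin{lemma}
\label{effective}
Let $s$ be a homogeneous polynomial over $K$ which does not vanish identically on $M$. There is a constant $C$ such that, for every product $\bR$ of $d$ of the $\bH_j$ and every $i\in\Z$,
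$$\int_M\big|\log\|s\|\big|\,c_1(\bR)\leq C\,\bH_0\cdot\bR,\qquad0<\bH_{i\pm1}\cdot\bR\leq C\,\bH_i\cdot\bR.$$
Here $c_1(\bR)$ is the corresponding product of the forms $\omega_j$.
\end{lemma}
\begin{proof}
Let $t$ be a nonzero section of a hermitian line bundle $\overline L$, such that $\|t\|\leq e^c$ at all archimedean places, with $c\geq0$. We claim that
\begin{equation}
\label{induction}
0\leq\int_M(c-\log\|t\|)\,c_1(\bR)\leq(\overline L+c\bH_0)\cdot\bR.
\end{equation}
Multiply the norm of $\overline L$ by $e^{-c}$ and intersect with $\bR$. The result is the height of $\operatorname{div}(t)$ with respect to $\bR$, which is nonnegative, plus one integral as above for each embedding of $K$. It is at most $(\overline L+c\bH_0)\cdot\bR$, because $\mathcal O(1)$ with the unscaled Fubini--Study norm is nef. This proves \eqref{induction}.

Taking $\overline L$ trivial, $t=1$ and $c=1$, we get $\bH_0\cdot\bR\geq\int_Mc_1(\bR)>0$. Taking for $t$ a multiple of $s$ with integral coefficients, we then get the first inequality.

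Next, write $f=[s_0:\dots:s_N]$ with polynomials of degree $m$ over $\mathcal O_K$. The pull-backs $f^*x_l$ of the coordinates generate $H_1$, so $s_l=t\cdot f^*x_l$ for a regular section $t$ of $mH_0-H_1$. The norm of $t$ is bounded in terms of the $s_l$ only. By \eqref{induction}, $\bH_1\cdot\bR\leq C\,\bH_0\cdot\bR$. The remaining cases follow by shifting the indices and replacing $f$ by $f^{-1}$.
\end{proof}

Now let $\bR$ be a product of $d-1$ of the $\bH_j$, and write $(i,j)=\bH_i\cdot\bH_j\cdot\bR$. By the arithmetic Hodge index theorem \cite[Theorem 3.2]{YZ}, we have $\overline L{}^2\cdot\bR\leq0$ whenever $L\cdot R=0$ on the generic fibre. So the pairing $(\cdot,\cdot)$ has at most one positive eigenvalue. This implies Ptolemy's inequality (see \cite[\S2]{Hu}):
\begin{equation}
\label{ptolemy}
\Big|\sqrt{(i,j)(i',j')}-\sqrt{(i,j')(i',j)}\Big|\leq\sqrt{(i,i')(j,j')}.
\end{equation}
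Indeed, replace by zero the diagonal of the Gram matrix of the four bundles. The new matrix still has at most one positive eigenvalue, and its trace is zero, so its determinant is nonpositive. If $x,y,z$ are the three square roots in \eqref{ptolemy}, this determinant is $(z^2-(x+y)^2)(z^2-(x-y)^2)$.

\subsection{A uniform integral bound}

Suppose that for some integer $p$ with $1\leq p\leq d/2$ we have
\begin{equation}
\label{plateau}
\lambda_{p-1}(f)<\lambda_p(f)=\dots=\lambda_{d-p}(f)>\lambda_{d-p+1}(f).
\end{equation}
Put $\Lambda=\lambda_p(f)$. The map $f^{-1}$ satisfies the same assumption, with the same $\Lambda$.

The next lemma is the arithmetic form of a theorem of Hu \cite{Hu}, whose method originates in his work with Jiang and is applied to heights by Hu and Song \cite{HS}. We claim no novelty for it, and include a proof by that method.

\begin{lemma}
\label{exponential}
Under assumption \eqref{plateau}, $\hat\delta_p(k)\leq C\Lambda^{|k|}$ for all $k\in\Z$.
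\end{lemma}
\begin{proof}
We can suppose that $k>0$. Set
$$w(i,j)=\bH_0^{\,d+1-p-i}\cdot\bH_1^{\,i}\cdot\bH_k^{\,p-j}\cdot\bH_{k+1}^{\,j}.$$
For $0\leq i\leq d-p$ and $0\leq j<p$, apply \eqref{ptolemy} to the pairs of indices $0,1$ and $k,k+1$, with
$$\bR=\bH_0^{\,d-p-i}\cdot\bH_1^{\,i}\cdot\bH_k^{\,p-1-j}\cdot\bH_{k+1}^{\,j}.$$
By Lemma \ref{effective}, all the values of $w$ are comparable to $\hat\delta_p(k)$, while $(0,1)\leq C\hat\delta_{p-1}(k)$ and $(k,k+1)\leq C\hat\delta_{p+1}(k)$. Hence
$$\left|\sqrt{\frac{w(i+1,j)\,w(i,j+1)}{w(i,j)\,w(i+1,j+1)}}-1\right|\leq C\,\frac{\sqrt{\hat\delta_{p-1}(k)\,\hat\delta_{p+1}(k)}}{\hat\delta_p(k)}.$$
By Theorem \ref{song}, the $k$-th root of the right-hand side tends to $\sqrt{\lambda_{p-1}(f)/\Lambda}<1$. Taking the product over $i$ and $j$, we find $\kappa<1$ such that
$$\frac{\hat\delta_p(k-1)\,\hat\delta_p(k+1)}{\hat\delta_p(k)^2}=1+O(\kappa^k).$$
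So $\log\hat\delta_p(k+1)-\log\hat\delta_p(k)$ converges exponentially fast. Its limit is $\log\Lambda$ by Theorem \ref{song}, and the lemma follows by summation.
\end{proof}

\begin{prop}
\label{integral bound}
Assume \eqref{plateau}, and let $s$ be as in Lemma \ref{effective}. Then for all $a,b\geq0$
$$\int_M\big|\log\|s\|\big|\ \omega_a^p\wedge\omega_{-b}^p\wedge\omega^{d-2p}\leq C\Lambda^{a+b}.$$
\end{prop}
\begin{proof}
Put $J(i,j)=\bH_a^{\,i}\cdot\bH_{-b}^{\,j}\cdot\bH_0^{\,d+1-i-j}$. By Lemma \ref{effective}, the integral is at most $CJ(p,p)$.

Inequality \eqref{ptolemy} gives $(0,0)(a,-b)\leq4\,(0,a)(0,-b)$ for every $\bR$. Thus
$$J(i,j)\,J(i+1,j+1)\leq4\,J(i+1,j)\,J(i,j+1)\qquad(0\leq i,j<p).$$
Multiplying these inequalities, we obtain
$$J(0,0)\,J(p,p)\leq4^{p^2}J(p,0)\,J(0,p)=4^{p^2}\hat\delta_p(a)\,\hat\delta_p(-b).$$
Since $J(0,0)$ is a positive constant, Lemma \ref{exponential} finishes the proof.
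\end{proof}

\begin{rem}
When $2p<d$, this bound does not by itself control the measures \eqref{measures}, because $f^b_*\nu_{a+b}$ involves $\omega_{-b}^{d-2p}$ in place of $\omega^{d-2p}$. On a symplectic manifold, the invariant form $\Theta_p$ lets us pass from one to the other.
\end{rem}

\subsection{The Gromov--Yomdin formula}

\begin{proof}[Proof of the Main Theorem, point (2)]
We can suppose that $f$ is loxodromic. Let $p\geq1$ be the least integer with $\lambda_p(f)=\lambda_n(f)$. By Lemma \ref{symmetry} and concavity, \eqref{plateau} holds on $M=X$ with $\Lambda=\lambda_n(f)$. For this $p$, Corollary \ref{domination} and \eqref{positivity} give
\begin{equation}
\label{final}
\mu_k\leq\frac C{k\Lambda^k}\sum_{b=0}^{k-1}\omega_{k-b}^p\wedge\omega_{-b}^p\wedge\omega^{2n-2p}.
\end{equation}
Let $s$ be a homogeneous polynomial over $\overline\Q$ which does not vanish identically on $X$. Enlarging $K$ if necessary, Proposition \ref{integral bound} shows that $\int|\log\|s\||\,d\mu_k$ is bounded.

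If $s$ vanishes on $\mathcal I$, then $\|s\|\leq C\dist(\cdot,\mathcal I)$. So the Proposition in Section \ref{intro} applies to any limit point $\mu$ of $(\mu_k)$, and \eqref{variational} yields
$$h_\mu(f)=\htop(f)=\log\lambda_n(f).$$

It remains to justify Remark \ref{models}. Letting $s$ vary, we see that $\mu$-almost every point is generic over $\overline\Q$; in particular $\mu(X^\circ)=1$. Suppose that $\mu(V)>0$ for some proper irreducible subvariety $V$, which we choose of minimal dimension. The strict transforms of $V$ by the iterates of $f$ have mass at least $\mu(V)$, and two distinct ones meet in a null set. So they are finite in number.

Hence some point which is generic over $\overline\Q$ has an orbit which is not Zariski-dense. All such points are conjugate under $\operatorname{Aut}(\C/\overline\Q)$, so none of them has a Zariski-dense orbit. This contradicts Lo Bianco's theorem \cite[Main Theorem]{LB} that the very general orbit of a loxodromic transformation is Zariski-dense.
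\end{proof}

\begin{proof}[Proof of the Main Theorem, point (3)]
Let $F$ be the given transformation of $\mathcal X\to T$. Shrinking $T$, we can suppose that it is affine and that $F$ induces a birational transformation $f_t$ of each fibre $X_t$. Let $M$ be a smooth projective compactification of $\mathcal X$ defined over a number field, of dimension $d=2n+\dim T$.

For $t$ outside a countable union of proper subvarieties, the $\lambda_i(f_t)$ are the relative dynamical degrees of $F$. We consider only such $t$, and we can suppose that $f_t$ is loxodromic. Define $p$ and $\Lambda$ from $f_t$ as in the previous proof. The product formula of Dinh and Nguy\^en \cite{DN} reads
$$\lambda_j(F)=\max\{\lambda_i(f_t)\ :\ 0\leq i\leq2n,\ \ j-\dim T\leq i\leq j\}.$$
So $F$ satisfies \eqref{plateau} on $M$, with the same $p$ and $\Lambda$.

Choose $s$ as in Lemma \ref{effective}, vanishing on the indeterminacy locus of $F$, and put
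$$A_k(t)=\frac1{k\Lambda^k}\sum_{b=0}^{k-1}\int_{X_t}\big|\log\|s\|\big|\ \omega_{k-b}^p\wedge\omega_{-b}^p\wedge\omega^{2n-2p}.$$
Over a compact subset of $T$, the pull-back of a K\"ahler form of $T$ is bounded by a multiple of $\omega$. By Fubini's theorem and Proposition \ref{integral bound} applied to $F$, the functions $A_k$ are bounded in $L^1_{\mathrm{loc}}(T)$. By Fatou's lemma, $\liminf_kA_k(t)<+\infty$ for almost every $t$.

For such a $t$, the indeterminacy locus of $f_t$ is contained in $\{s=0\}$, and \eqref{final} holds on $X_t$ with a constant depending on $t$. Therefore $f_t$ satisfies the hypothesis of the Proposition in Section \ref{intro} along a subsequence, and $\htop(f_t)=\log\Lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} E. Bedford and J. Diller, Energy and invariant measures for birational surface maps, \emph{Duke Math. J.} 128 (2005).

\bibitem{Bo} S. Boucksom, Le c\^one k\"ahl\'erien d'une vari\'et\'e hyperk\"ahl\'erienne, \emph{C. R. Acad. Sci. Paris S\'er. I} 333 (2001).

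\bibitem{Bu} D. Burguet, A proof of Yomdin--Gromov's algebraic lemma, \emph{Israel J. Math.} 168 (2008).

\bibitem{DO} F. A. Denisi, K. Oguiso, C. Onorati, F. Rizzo and S. Viktorova, Algebraic entropy of birational automorphism groups in families of hyper-K\"ahler manifolds, arXiv:2610.05173.

\bibitem{DTV} H. De Th\'elin and G. Vigny, Entropy of meromorphic maps and dynamics of birational maps, \emph{M\'em. Soc. Math. Fr.} 122 (2010).

\bibitem{DDG} J. Diller, R. Dujardin and V. Guedj, Dynamics of meromorphic maps with small topological degree III: geometric currents and ergodic theory, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, \emph{Comment. Math. Helv.} 86 (2011).

\bibitem{DS} T.-C. Dinh and N. Sibony, Regularization of currents and entropy, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 37 (2004).

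\bibitem{Du} R. Dujardin, Laminar currents and birational dynamics, \emph{Duke Math. J.} 131 (2006).

\bibitem{Fu} A. Fujiki, A theorem on bimeromorphic maps of K\"ahler manifolds and its applications, \emph{Publ. Res. Inst. Math. Sci.} 17 (1981).

\bibitem{GV} T. Gauthier and G. Vigny, Complex dynamics of birational maps of $\Pj^k$ defined over a number field, preprint, 2023.

\bibitem{Gr2} M. Gromov, Entropy, homology and semialgebraic geometry, S\'eminaire Bourbaki, \emph{Ast\'erisque} 145--146 (1987).

\bibitem{Gr1} M. Gromov, On the entropy of holomorphic maps, \emph{Enseign. Math.} 49 (2003).

\bibitem{GHJ} M. Gross, D. Huybrechts and D. Joyce, \emph{Calabi--Yau manifolds and related geometries}, Springer, 2003.

\bibitem{Gu1} V. Guedj, Entropie topologique des applications m\'eromorphes, \emph{Ergodic Theory Dynam. Systems} 25 (2005).

\bibitem{Gu2} V. Guedj, Ergodic properties of rational mappings with large topological degree, \emph{Ann. of Math.} 161 (2005).

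\bibitem{HT} B. Hassett and Y. Tschinkel, Flops on holomorphic symplectic fourfolds and determinantal cubic hypersurfaces, \emph{J. Inst. Math. Jussieu} 9 (2010).

\bibitem{Hu} F. Hu, Degree growth of rational and meromorphic self-maps, arXiv:2610.18094.

\bibitem{HS} F. Hu and J. Song, Height growth of rational self-maps, arXiv:2610.33570.

\bibitem{Ja} S. Jang, Kummer rigidity for hyperk\"ahler automorphisms, arXiv:2109.06722.

\bibitem{JR} M. Jonsson and P. Reschke, On the complex dynamics of birational surface maps defined over number fields, \emph{J. Reine Angew. Math.} 744 (2018).

\bibitem{LB} F. Lo Bianco, On the primitivity of birational transformations of irreducible holomorphic symplectic manifolds, \emph{Int. Math. Res. Not.} (2019).

\bibitem{LZ} M. Luo and Q. Zhou, Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds, arXiv:2610.28617.

\bibitem{Mo} A. Moriwaki, \emph{Arakelov geometry}, Transl. Math. Monogr. 244, Amer. Math. Soc., 2014.

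\bibitem{Og} K. Oguiso, A remark on dynamical degrees of automorphisms of hyperk\"ahler manifolds, \emph{Manuscripta Math.} 130 (2009).

\bibitem{So} J. Song, A high-codimensional Yuan's inequality and its application to higher arithmetic degrees, arXiv:2306.11591.

\bibitem{Vi} G. Vigny, Hyperbolic measure of maximal entropy for generic rational maps of $\Pj^k$, \emph{Ann. Inst. Fourier} 64 (2014).

\bibitem{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem{Yo} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\bibitem{YZ} X. Yuan and S.-W. Zhang, The arithmetic Hodge index theorem for adelic line bundles, \emph{Math. Ann.} 367 (2017).

\end{thebibliography}

\end{document}
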